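\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\m}{{\sf m}}
\newcommand{\AVR}{{\sf AVR}_{\sf m}}
\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Per}{{\rm Per}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title[Sharp stability of log-Sobolev inequalities]{Sharp stability of log-Sobolev and isoperimetric inequalities in ${\sf CD}(0,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Log-Sobolev inequality, isoperimetric inequality, quantitative stability, rigidity, ${\sf CD}(0,N)$ condition.}

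\begin{document}

\begin{abstract}
For all $p,N>1$ we add a remainder term to the sharp $L^p$-log-Sobolev inequality of Balogh, Krist\'aly and Tripaldi on ${\sf CD}(0,N)$ spaces with Euclidean volume growth. The deficit of $u$ controls the power $\max\{2,N\}$ of the $L^1$-distance from $|u|^p$ to the Gaussians, with a constant depending only on $p$ and $N$. This exponent is optimal for all $p$ and $N$; for integer $N$ it is optimal already among smooth Riemannian manifolds. The main ingredient is a quantitative isoperimetric inequality with the same exponent. No non-branching assumption is made, so we also obtain the equality cases of both inequalities in arbitrary ${\sf CD}(0,N)$ spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The sharp $L^p$-log-Sobolev inequality in the Euclidean space goes back to Del Pino and Dolbeault \cite{DD} and Gentil \cite{Gentil}. Balogh, Krist\'aly and Tripaldi \cite{BKT} extended it to metric measure spaces $(X,d,\m)$ that satisfy the condition $\CD(0,N)$ of Lott--Villani \cite{LV} and Sturm \cite{Sturm} and have positive \textit{asymptotic volume ratio}
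$$\AVR=\lim_{r\to\infty}\frac{\m(B(x,r))}{\sigma_Nr^N},\qquad \sigma_N=\frac{\pi^{N/2}}{\Gamma(\frac N2+1)}.$$
Given $p,N>1$ and $p'=\frac p{p-1}$, their main theorem says that every $u\in W^{1,p}(X,d,\m)$ with $\int_X|u|^pd\m=1$ has a nonnegative \textit{deficit}
\begin{equation}\label{LSI}
\delta(u):=\frac Np\log\left(\mathcal L_{p,N}\AVR^{-\frac pN}\int_X|\nabla u|^pd\m\right)-\int_X|u|^p\log|u|^pd\m\ \ge\ 0,
\end{equation}
where $\mathcal L_{p,N}=\frac pN\big(\frac{p-1}e\big)^{p-1}\big(\sigma_N\Gamma(\frac N{p'}+1)\big)^{-p/N}$, and that the constant is sharp on each such space.

The equality case, left open in \cite[\S6]{BKT}, was settled for \textit{essentially non-branching} spaces by Nobili and Violo \cite{NV}, who built on the isoperimetric rigidity theorem of Cavalletti and Manini \cite{CM}. In that class, $\delta(u)=0$ forces $X$ to be a volume cone and $|u|^p$ to be one of the Gaussian densities
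$$G_{x_0,\ell}=\frac{e^{-(d(x_0,\cdot)/\ell)^{p'}}}{\int_Xe^{-(d(x_0,\cdot)/\ell)^{p'}}d\m},\qquad x_0\in X,\ \ell>0.$$

The next question is whether $\delta(u)$ controls the distance to this family. For the Euclidean theory we refer to Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} when $p=2$, and to Balogh and Krist\'aly \cite{BK2} and Figalli, van Hintum and Tiba \cite{FHT} for general $p$; there the optimal remainder is quadratic. Under nonnegative Ricci curvature and Euclidean volume growth, Nobili and Violo \cite{NV2} proved a qualitative stability theorem for the Sobolev inequality by compactness. Under a positive curvature bound, quantitative results were obtained for the L\'evy--Gromov inequality by Cavalletti, Maggi and Mondino \cite{CMM}, for the spectral gap by Cavalletti, Mondino and Semola \cite{CMS}, and for the distribution of almost extremal functions of the Sobolev and log-Sobolev inequalities by Fathi and Violo \cite{FV}. We know of no quantitative stability estimate for \eqref{LSI}, with any exponent, that is valid on all Riemannian manifolds with nonnegative Ricci curvature and Euclidean volume growth.

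Our first result gives such an estimate, with the optimal exponent, under the hypotheses of \cite{BKT} alone. We put
$$\kappa=\max\{2,N\},\qquad \mathcal A(u)=\inf_{x_0\in X,\ \ell>0}\int_X\big||u|^p-G_{x_0,\ell}\big|\,d\m,$$
and we define the length scale $\ell_u$ of $u$ by $\ell_u^{-p}=\frac{p'}N(p-1)^p\int_X|\nabla u|^pd\m$.

\begin{theorem}\label{main}
Let $p,N>1$. There are $c,C,\delta_0>0$, depending only on $p$ and $N$, with the following property. If $(X,d,\m)$ is a $\CD(0,N)$ space with $\AVR>0$ and $u\in W^{1,p}(X,d,\m)$ satisfies $\int_X|u|^pd\m=1$, then
\begin{equation}\label{improved}
\int_X|u|^p\log|u|^pd\m+c\,\mathcal A(u)^{\kappa}\le\frac Np\log\left(\mathcal L_{p,N}\AVR^{-\frac pN}\int_X|\nabla u|^pd\m\right).
\end{equation}
More precisely, if $\delta(u)\le\delta_0$, there is $x_0\in X$ such that
\begin{gather}
\int_X\big||u|^p-G_{x_0,\ell_u}\big|\,d\m\le C\delta(u)^{1/\kappa},\label{close}\\
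1\le\frac{\m(B(x_0,r))}{\AVR\sigma_Nr^N}\le\Big(1+C\delta(u)^{1/\kappa}\max\{1,\ell_u/r\}\Big)^N,\qquad\forall r>0.\label{cone}
\end{gather}
For every $p,N>1$, inequality \eqref{improved} becomes false if $\kappa$ is replaced by a smaller number. When $N$ is an integer, it then fails even in the class of smooth complete $N$-dimensional Riemannian manifolds with nonnegative sectional curvature.
\end{theorem}

In particular, for $N>2$ the quadratic Euclidean estimate does not hold uniformly under nonnegative curvature. The obstruction is a cone whose tip has been blunted at scale $\eta$. This changes the deficit by $O(\eta^N)$, but it removes all possible centres within distance $\eta$ of the tip.

Theorem \ref{main} rests on a quantitative form of the sharp isoperimetric inequality of Balogh and Krist\'aly \cite{BK}. For a Borel set $E$ with $0<\m(E)<\infty$, let
$$r_E=\left(\frac{\m(E)}{\AVR\sigma_N}\right)^{\frac1N},\qquad \delta_{\rm iso}(E)=\frac{\Per(E)}{N(\AVR\sigma_N)^{\frac1N}\m(E)^{\frac{N-1}N}}-1\ \ge\ 0.$$

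\begin{theorem}\label{iso}
Let $N>1$. There are $C,\delta_0>0$, depending only on $N$, with the following property. If $(X,d,\m)$ is a $\CD(0,N)$ space with $\AVR>0$ and $\delta_{\rm iso}(E)\le\delta_0$, then there is $x_0\in X$ such that
\begin{equation}\label{iso-stab}
\m\big(E\triangle B(x_0,r_E)\big)\le C\,\delta_{\rm iso}(E)^{1/\kappa}\,\m(E).
\end{equation}
For $N\ge2$ the exponent $1/\kappa=1/N$ is optimal, even if the radius of the ball may be chosen freely.
\end{theorem}

In Euclidean and normed spaces the optimal exponent is $1/2$, see Fusco, Maggi and Pratelli \cite{FuMP} and Figalli, Maggi and Pratelli \cite{FiMP}. The exponent $1/N$ is that of Diskant's inradius estimate for convex bodies \cite{Diskant}, and our proof also proceeds through an inradius estimate.

We call $X$ a \textit{volume cone at} $x_0$ if $\m(B(x_0,r))=\AVR\sigma_Nr^N$ for all $r>0$. The following consequence removes the non-branching hypothesis from the corresponding statements in \cite{CM,NV}.

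\begin{corollary}\label{rigid}
Let $p,N>1$ and let $(X,d,\m)$ be a $\CD(0,N)$ space with $\AVR>0$. Then $\delta(u)=0$ if and only if $X$ is a volume cone at some point $x_0$ and $u=\pm G_{x_0,\ell}^{1/p}$ for some $\ell>0$. Likewise, $\delta_{\rm iso}(E)=0$ if and only if $X$ is a volume cone at some point $x_0$ and $E$ is a ball centred at $x_0$, up to a null set.
\end{corollary}

Let us describe the proofs. In the spirit of the selection principle of Cicalese and Leonardi \cite{CL}, we replace a set with isoperimetric deficit $\delta$ by a nearby set $F$ whose normalized mean curvature is, in a weak sense, $k=1+O(\sqrt\delta)$. On a manifold, the Heintze--Karcher comparison \cite{HK} would bound the volume of $F$ in terms of $\int_{\partial F}k^{-1}$, with a gain when the inradius is small. It would also bound $\AVR$ in terms of $\int_{\partial F}k^{N-1}$; this is the Willmore-type inequality of Agostiniani, Fogagnolo and Mazzieri \cite{AFM}. In a suitable sum of the two bounds the terms linear in $k-1$ cancel, and the inradius is forced to be $1-O(\delta^{1/\kappa})$. As in \cite{CM}, the Bishop--Gromov inequality then shows that the inscribed ball fills most of $F$.

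The main difficulty is that geodesics may branch, so that the needle decomposition of Cavalletti and Mondino \cite{CMo} is not available. We replace it by maximal flows and minimal cuts between the level sets of the signed distance from $F$. Finally, Theorem \ref{main} is obtained by applying Theorem \ref{iso} to one superlevel set of $|u|$ and propagating the information along radial geodesics.

Section \ref{sec2} collects the tools. Theorem \ref{iso} is proved in Section \ref{sec3}, and Theorem \ref{main} and Corollary \ref{rigid} in Section \ref{sec4}. Section \ref{sec5} contains remarks on related questions.

\section{Preliminaries}\label{sec2}

\subsection{Properties of $\CD(0,N)$ spaces}
Throughout, $(X,d,\m)$ is a $\CD(0,N)$ space with $\AVR>0$ and, as usual, ${\rm supp}\,\m=X$. Thus $X$ is proper and geodesic. We write $d_A$ for the distance from $A$, $A^s=\{d_A<s\}$, and $|\mu|$ for the total mass of a measure $\mu$. Our statements are invariant under multiplication of $d$ and $\m$ by constants, with $u$ renormalized accordingly. We therefore fix the conventions
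$$\AVR\sigma_N=1,\qquad n=N-1,\qquad q=p'.$$
We remain free to replace $(d,\m)$ by $(\lambda d,\lambda^N\m)$. By the Bishop--Gromov inequality \cite{Sturm}, the ratio $\m(B(x,r))/r^N$ is non-increasing in $r$, and it is at least $1$.

We use the curvature condition in the following form. Let $\mu_0,\mu_1$ be compactly supported probability measures with $v_i\mu_i\le\m$, where $v_0,v_1\ge0$ are constants. Then there is a $W_2$-optimal plan on geodesics from $\mu_0$ to $\mu_1$ whose marginals $\mu_\theta$, $0<\theta<1$, satisfy
\begin{equation}\label{CD}
\mu_\theta(Z)=1\quad\Longrightarrow\quad\m(Z)^{\frac1N}\ge(1-\theta)v_0^{\frac1N}+\theta v_1^{\frac1N}.
\end{equation}
This follows from the convexity of the R\'enyi entropy and H\"older's inequality. A singular marginal is allowed when $v_i=0$; see \cite[Theorem 30.5]{Villani}.

Following \cite{BK}, apply \eqref{CD} to the uniform measures on a compact set $A$ and on a ball of radius $R$ centred in $A$, with $\theta=s/(R+1+{\rm diam}\,A)$, and let $R\to\infty$. By inner regularity we get
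\begin{equation}\label{growth}
\m(A^s)^{\frac1N}\ge\m(A)^{\frac1N}+s
\end{equation}
for every nonempty Borel set $A$ and every $s>0$. Using \eqref{growth} for $r<r_0$ and Bishop--Gromov for $r>r_0$, we obtain
\begin{equation}\label{onescale}
\m(B(x_0,r_0))^{\frac1N}\le(1+\eta)r_0\quad\Longrightarrow\quad r\le\m(B(x_0,r))^{\frac1N}\le r+\eta\max\{r,r_0\},\quad\forall r>0.
\end{equation}

The next two lemmas are versions of the well-known measure contraction and Laplacian comparison properties. For a compact set $A$ and a nonempty closed set $K$, let $U(A,K)$ be the union of all shortest segments from points of $A$ to $K$. This is a compact set, and $A_j\downarrow A$ implies $U(A_j,K)\downarrow U(A,K)$. For $0<\theta<1$, let $A_\theta$ be the set of points $z$ lying on a shortest segment from some $y\in A$ to $K$ and having $d_K(z)=\theta d_K(y)$.

\begin{lemma}\label{contraction}
One has $\m(A_\theta)\ge\theta^N\m(A)$. Moreover, on $(0,\infty)$ the image of $\m|_{U(A,K)}$ under $d_K$ has the form $r^nj(r)\,dr$, with $j$ non-increasing.
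\end{lemma}

\begin{proof}
We may assume $\m(A)>0$ in the first claim. Let $\mu_1$ be the uniform probability on $A$, and let $\mu_0$ be its image under a Borel nearest point map to $K$. Every optimal plan satisfies $d(x,y)=d_K(y)$ almost surely. Hence $\mu_\theta(A_\theta)=1$, and \eqref{CD} applies with $v_0=0$.

The set $U(A,K)$ contains all shortest segments from its own points to $K$. So the image measure $\nu$ satisfies $\nu(\theta I)\ge\theta^N\nu(I)$ for all compact $I\subset(0,\infty)$. This says that $r^{-N}\nu$, written in the variable $\log r$, has a nonpositive distributional derivative, which is the second claim.
\end{proof}

Given $x_0\in X$, let $d_0=d(x_0,\cdot)$. For a Lipschitz function $v$ and $y\neq x_0$, put
$$\partial^+v(y)=\limsup\frac{v(y)-v(z)}{d(y,z)},$$
where $z\to y$ among the points $z\ne y$ with $d_0(z)+d(z,y)=d_0(y)$. Clearly $|\partial^+v|\le|Dv|$, where $|Dv|$ is the local Lipschitz constant.

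\begin{lemma}\label{radial}
If $v\ge0$ is Lipschitz and $v,\ d_0|Dv|\in L^1(X,\m)$, then $\int_X(Nv+d_0\,\partial^+v)\,d\m\ge0$.
\end{lemma}

\begin{proof}
After multiplying by a non-increasing cut-off function of $d_0$, we may assume that $v$ has compact support. Take $K=\{x_0\}$, and let $v_\theta(y)$ be the minimum of $v$ on $\{y\}_\theta$. If $A\subset\{v_\theta>t\}$ is compact, then $A_\theta\subset\{v>t\}$. Lemma \ref{contraction} and the layer cake formula give $\int(v-v_\theta)\,d\m\ge(1-\theta^{-N})\int v\,d\m$. Divide by $1-\theta$, let $\theta\to1$, and use Fatou's lemma.
\end{proof}

\subsection{Sobolev functions and perimeter}
The space $X$ is doubling and supports a Poincar\'e inequality \cite{Rajala}. Hence ${\rm Lip}_c(X)$ is dense in $W^{1,p}(X,d,\m)$, and the minimal weak upper gradient $|\nabla v|$ of a Lipschitz function equals $|Dv|$ a.e.; see \cite{Cheeger} and \cite[\S2]{BKT}. In particular, $|Dv|=0$ a.e.\ on each level set of $v$.

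By Ambrosio, Di Marino and Gigli \cite[Theorem 3.6]{ADG}, the perimeter of a set of finite measure is the relaxation of the Minkowski content $\m^+(A)=\liminf_{s\to0^+}\m(A^s\setminus A)/s$:
\begin{equation}\label{relax}
\Per(E)=\inf\Big\{\liminf_{j\to\infty}\m^+(E_j):\ \m(E_j\triangle E)\to0\Big\}.
\end{equation}
With \eqref{growth}, this gives $\Per(E)\ge N\m(E)^{n/N}$. We also use the co-area inequality \cite{Miranda}: for $v\in{\rm Lip}_c(X)$ and every Borel function $h\ge0$,
\begin{equation}\label{coarea}
\int_0^\infty h(t)\,\Per(\{v>t\})\,dt\le\int_{\{v>0\}}h(v)|Dv|\,d\m.
\end{equation}

\subsection{Flows and cuts}
Let $S,S'$ be compact metric spaces with finite measures $\mu,\mu'$, and fix a closed relation in $S\times S'$. A \textit{flow} is a nonnegative measure $\pi$ on the relation whose marginals satisfy $\pi_1\le\mu$ and $\pi_2\le\mu'$. A \textit{cut} is a pair of Borel sets $Y\subset S$, $Z\subset S'$ such that $Z$ contains every point related to a point of $Y$.

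\begin{lemma}\label{maxflow}
There are a flow $\pi$ and a cut $(Y,Z)$ with $|\pi|=\mu(S\setminus Y)+\mu'(Z)$. This cut maximizes $\mu(Y)-\mu'(Z)$, and the second marginal of $\pi|_{Y\times S'}$ is $\mu'|_Z$.
\end{lemma}

\begin{proof}
For every flow and every cut,
$$\mu(S\setminus Y)+\mu'(Z)-|\pi|=(\mu-\pi_1)(S\setminus Y)+(\mu'-\pi_2)(Z)+\pi((S\setminus Y)\times Z),$$
and the three terms on the right are nonnegative. Let $\pi$ be a flow of maximal mass. Strassen's theorem \cite[Theorem 11]{Strassen} says that the infimum of the left side over all cuts is $0$. (To equalize the total masses, add an isolated point related to nothing.) Choose cuts $(Y_j,Z_j)$ for which the left side is at most $2^{-j}$. Then $Y=\liminf Y_j$ and $Z=\liminf Z_j$ form a cut, for which all three terms vanish by the Borel--Cantelli lemma. The assertions follow.
\end{proof}

\section{Quantitative isoperimetric inequality: proof of Theorem \ref{iso}}\label{sec3}

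In this section $C$ denotes constants depending only on $N$.

\subsection{Selection of a set with almost constant mean curvature}
Let $\m(E)=1$, and let $\delta>\delta_{\rm iso}(E)$ be small in terms of $N$. It suffices to find $x_0$ with $\m(E\triangle B(x_0,1))\le C\delta^{1/\kappa}$. This conclusion passes to limits in $\delta$ and to $L^1$-limits in $E$, because the centres remain in a bounded set and $X$ is proper. By \eqref{relax} and rescaling, we may thus assume that
$$\m(E^s)\le1+Ns(1+\delta)$$
for some $s>0$, which can be taken as small as we wish.

For a Borel set $A$, let $A^{(s)}=\{x:\m(A\cap B(x,s))>0\}\subset A^s$. This is the open $s$-neighbourhood of ${\rm supp}(\m|_A)$. Put
$$\mathcal J(A)=\m(A^{(s)})-\Psi(\m(A)),\qquad\Psi(v)=(v^{1/N}+s)^N.$$
We consider $\mathcal J$ on the complete metric space of sets with $\frac12\le\m(A)<\infty$, modulo null sets, with the distance $\m(A\triangle A')$. It is nonnegative by \eqref{growth} and lower semicontinuous by Fatou's lemma, and $\mathcal J(E)\le Ns\delta$. Ekeland's variational principle \cite{Ekeland} gives a set $F$ such that
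\begin{equation}\label{ekeland}
\mathcal J(F)+s\sqrt\delta\,\m(E\triangle F)\le Ns\delta,\qquad \mathcal J(A)\ge\mathcal J(F)-s\sqrt\delta\,\m(A\triangle F)\quad\text{for all }A.
\end{equation}
In particular, $\m(E\triangle F)\le N\sqrt\delta$.

Let $H=X\setminus F^{(s)}$ and $\hat F=\{d_H\ge s\}$. Then $\hat F\supset{\rm supp}(\m|_F)$ and $\hat F^s=F^{(s)}$. Since $\Psi'\ge1$, we have $\mathcal J(\hat F)\le\mathcal J(F)-\m(\hat F\setminus F)$, so \eqref{ekeland} gives $\hat F=F$ up to a null set. We replace $F$ by $\hat F$. Then
$$F=\{d_H\ge s\},\qquad H=\{d_F\ge s\}.$$
The set $F$ is compact, because $\m(F^s)<\infty$ and all balls of radius $s$ have measure at least $s^N$.

We now rescale the space, and $s$ with it, by a factor $1+O(\sqrt\delta)$, so that $\m(F)=1$. Since $s$ is small, \eqref{ekeland} gives
\begin{equation}\label{shell}
\m(F^s\setminus F)\le Ns(1+3\delta).
\end{equation}
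Define $k_-<1<k_+$ by $(1+k_\pm s)^n=(1+s)^n\pm2s\sqrt\delta$, so that $|k_\pm-1|\le C\sqrt\delta$. As $\Psi'(1)=(1+s)^n$, it follows from \eqref{ekeland} that, when $\m(A\triangle F)\to0$,
\begin{align}
\m(F^s\setminus A^s)&\le\big((1+k_+s)^n+o(1)\big)\,\m(F\setminus A)&&\text{if }A\subset F,\label{in}\\
\m(A^s\setminus F^s)&\ge\big((1+k_-s)^n-o(1)\big)\,\m(A\setminus F)&&\text{if }A\supset F.\label{out}
\end{align}

\begin{proposition}\label{inradius}
The set $F$ contains a ball $B(x_0,r_1)$ with $r_1=1-C\delta^{1/\kappa}$.
\end{proposition}

This implies \eqref{iso-stab}. Indeed, $r_1^N\le\m(B(x_0,r_1))\le1$, and Bishop--Gromov gives $\m(B(x_0,r))\le(r/r_1)^N$ for $r\ge r_1$. Hence $\m(F\triangle B(x_0,r))\le C\delta^{1/\kappa}$ whenever $r=1+O(\sqrt\delta)$, and in particular for $r=r_E$. The next three subsections prove Proposition \ref{inradius}.

\subsection{A Brunn--Minkowski inequality for three levels}
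Let $f=s-d_H$ on $F$ and $f=d_F$ outside $F$. This function is proper. It is $1$-Lipschitz, since a segment leaving $F$ passes through a point of $F$ where $f=0$. We say that $x$ and $y$ are \textit{related} if $d(x,y)=|f(x)-f(y)|$, and we write $x\prec y$ if $d(x,y)=f(y)-f(x)$. The relation $\prec$ is transitive. We work in the closed set
$$X_*=\{x:\ x\prec y\text{ for some }y\in H\}=H\cup\{f=s-d_H\}.$$
It contains $F\cup H$, and $x\prec y\in X_*$ implies $x\in X_*$. For $Y\subset X_*$, let $\wt Y$ be the set of points of $X_*$ that are related to some point of $Y$.

By Lemma \ref{contraction}, with $K=F$ and with $K=H$, the measure $f_\#\m$ is absolutely continuous. We can therefore disintegrate
$$\m|_{X_*}=\int_{\mathbb R}\m_t\,dt,$$
where $t\mapsto\m_t$ is a Borel family of finite measures on the compact sets $S_t=X_*\cap\{f=t\}$. When $1+kt>0$, we put
$$\m_t^k=(1+kt)^{-n}\,\m_t.$$
Flows and cuts between two levels always refer to the relation just defined.

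\begin{lemma}\label{three}
For a.e.\ triple $t_0<t<t_1$ and every rational $k>0$ with $1+kt_0>0$, the following holds. Let $W\subset S_{t_0}$ and $Y\subset S_{t_1}$ be Borel sets, and let $\pi$ be a flow between $\m_{t_0}^k$ and $\m_{t_1}^k$ concentrated on $W\times Y$. Then every Borel set $Z\supset S_t\cap\wt W\cap\wt Y$ satisfies $\m_t^k(Z)\ge|\pi|$.
\end{lemma}

\begin{proof}
We may fix $k$ and, by inner regularity, consider only compact $W$ and $Y$. The counterexamples $(t_0,t,t_1,W,Y,\pi)$, that is, the data with $\m^k_t(\wt W\cap\wt Y)<|\pi|$, form a Borel set for the Hausdorff and weak topologies. Suppose that its projection to $\mathbb R^3$ has positive measure. By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{Kechris} and Lusin's theorem, we can choose counterexamples continuously over a compact set of triples of positive measure. By polar coordinates, this set meets some half-line
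$$\big(1+kt_0(\xi),\,1+kt(\xi),\,1+kt_1(\xi)\big)=\xi\,(c_0,c,c_1),\qquad\xi>0,$$
in a compact set $I$ of parameters of positive length. Write $c=(1-\theta)c_0+\theta c_1$, let $(W_\xi,Y_\xi,\pi_\xi)$ be the chosen counterexamples, and put
$$\Pi=\int_I\xi^n\pi_\xi\,d\xi,\qquad Z=\bigcup_{\xi\in I}S_{t(\xi)}\cap\wt W_\xi\cap\wt Y_\xi.$$
By a change of variables, the marginals of $\Pi$ are at most $kc_0^{-N}\m$ and $kc_1^{-N}\m$, while
\begin{equation}\label{small}
\m(Z)=\frac{c^N}k\int_I\xi^n\,\m^k_{t(\xi)}(Z)\,d\xi<\frac{c^N}k|\Pi|.
\end{equation}

Let $\mu_0,\mu_1$ be the marginals of $\Pi/|\Pi|$. As in the localization method \cite{CMo}, we use that monotone transport along $\prec$ is optimal for the quadratic cost. Under $\Pi$ we have $x\prec y$, and $f(y)$ is an increasing affine function of $f(x)$. Hence every coupling $\Pi'$ of $\mu_0$ and $\mu_1$ satisfies
$$\int d^2\,d\Pi'\ge\int|f(y)-f(x)|^2d\Pi'\ge W_2^2(f_\#\mu_0,f_\#\mu_1)=\frac1{|\Pi|}\int d^2\,d\Pi.$$
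If $\Pi'$ is optimal, equality holds throughout. The optimal plan on the line is unique, so $\Pi'$-a.e.\ pair satisfies $x\prec y$ and $(x,y)\in W_\xi\times Y_\xi$ for some $\xi\in I$. Thus $\mu_\theta(Z)=1$ for \textit{every} optimal plan on geodesics. Now \eqref{CD}, with $v_i=c_i^N|\Pi|/k$, gives $\m(Z)\ge c^N|\Pi|/k$. This contradicts \eqref{small}.
\end{proof}

\subsection{First variation}
We next translate \eqref{in} and \eqref{out} into properties of the measures $\m_t$.

\begin{lemma}\label{variation}
{\rm (i)} For a.e.\ pair $(t,R)$ with $t\in(0,s)$ and $R\notin[0,s]$, every compact set $Y\subset S_R$ with $\m_t(\wt Y)=0$ has $\m_R(Y)=0$.

{\rm (ii)} Assume either that $R>s$, $k>k_+$ and $(a,b)=(0,s)$, or that $R<0$, $0<k<k_-$ and $(a,b)=(s,0)$. There is $\gamma<1$ such that, for a.e.\ $(t',t'')\in(0,s)^2$ close enough to $(a,b)$,
$$\m^k_{t''}(\wt Y)\le\gamma\,\m^k_{t'}(\wt Y)\qquad\text{for all compact }Y\subset S_R.$$
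\end{lemma}

\begin{proof}
Each closed subset of $X$ has a countable family of compact subsets whose decreasing intersections give all its compact subsets. The inequalities below pass to decreasing intersections. Their exceptional null sets of levels can therefore be chosen independently of the compact set involved.

(i) Let $Y\subset H$ be compact. Then $U(Y,F)\subset X_*$, and $d_F=f$ on this set. Lemma \ref{contraction} gives $\m_t(U(Y,F))\ge(t/R)^n\m_R(Y)$ for a.e.\ $0<t<R$. Since $U(Y,F)\subset\wt Y$, the claim follows for $R>s$. For $R<0$, use compact sets $Y\subset F$ and the sets $U(Y,H)\subset\wt Y$, on which $d_H=s-f$.

(ii) Let $R>s$ and let $Y\subset S_R$ be compact and nonempty. Note that $d_Y\ge R$ on $F$. Put $L_\eta=F\cap\{d_Y\le R+\eta\}$. As $\eta\downarrow0$, the sets $U_\eta=U(L_\eta,Y)$ decrease to $U_0=\wt Y\cap\{0\le f\le R\}$, and $d_Y=R-f$ on $U_0$. By Lemma \ref{contraction},
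$$\m_t(\wt Y)=(R-t)^nj(t)\quad\text{for a.e. }t\in(0,R),$$
with $j$ non-decreasing. The same lemma, applied to $U_\eta$, gives
$$\frac{\m(L_\eta)}{\int_R^{R+\eta}r^ndr}\le\frac{\m(U_\eta\cap\{R-h\le d_Y\le R\})}{\int_{R-h}^Rr^ndr},\qquad0<h<R.$$
Letting $\eta\to0$ and then $h\to0$, we find $\limsup_{\eta\to0}\m(L_\eta)/\eta\le R^nj(0^+)$.

Take $A=F\setminus L_\eta$ in \eqref{in}. Since $d_Y>R+\eta-s$ on $A^s$, the set $F^s\setminus A^s$ contains $\wt Y\cap\{s-\eta\le f<s\}$. Dividing by $\eta$ and letting $\eta\to0$, we obtain
$$(R-s)^nj(s^-)\le(1+k_+s)^nR^nj(0^+).$$
As $j(t'')\le j(s^-)$ and $j(0^+)\le j(t')$, this gives
$$\m_{t''}(\wt Y)\le(1+k_+s)^n\left(\frac{R(R-t'')}{(R-s)(R-t')}\right)^n\m_{t'}(\wt Y).$$
The fraction does not depend on $Y$ and tends to $1$ as $(t',t'')\to(0,s)$. Since $k>k_+$, the claim follows.

For $R<0$, put $L_\eta=H\cap\{d_Y\le s-R+\eta\}$. Now $U_0=\wt Y\cap\{R\le f\le s\}$, and $d_Y=f-R$ on $U_0$. Hence $\m_t(\wt Y)=(t-R)^nj(t)$ for a.e.\ $t\in(R,s)$, with $j$ non-increasing, and $\limsup_{\eta\to0}\m(L_\eta)/\eta\le(s-R)^nj(s^-)$. The set $A=F\cup\{d_Y\le\eta-R\}$ satisfies
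$$A^s\setminus F^s\subset L_\eta,\qquad\wt Y\cap\{0<f\le\eta\}\subset A\setminus F\subset\{0<f\le\eta\}.$$
Thus \eqref{out} gives $(1+k_-s)^n|R|^nj(0^+)\le(s-R)^nj(s^-)$, and we conclude as before.
\end{proof}

\begin{lemma}\label{hall}
For a.e.\ $t\in(0,s)$ and a.e.\ $R>s$, every cut $(Y,Z)$ between $S_R$ and $S_t$ satisfies $\m_R^{k_+}(Y)\le\m_t^{k_+}(Z)$. The same holds for a.e.\ $R\in(-1/k_+,0)$, with $k_-$ in place of $k_+$.
\end{lemma}

\begin{proof}
It suffices to prove the inequality for each rational $k$ allowed in Lemma \ref{variation}(ii), and then to let $k\to k_\pm$. By Fubini's theorem, for a.e.\ $(t,R)$ we can choose $t',t''$ as in Lemma \ref{variation}(ii) with the following additional properties. Both $t$ and $t''$ lie between $t'$ and $R$; Lemma \ref{three} holds for the levels $t',t,R$ and for the levels $t',t'',R$; and Lemma \ref{variation}(i) holds for $(t',R)$.

Let $\pi$ and $(Y_0,Z_0)$ be given by Lemma \ref{maxflow} for the measures $\m_R^k$ and $\m^k_{t'}$. For compact $Y\subset Y_0$, Lemmas \ref{three} and \ref{variation}(ii) give
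$$\pi(Y\times S_{t'})\le\m^k_{t''}(\wt Y)\le\gamma\,\m^k_{t'}(\wt Y)\le\gamma\,\m^k_{t'}(Z_0).$$
The supremum of the left side over such $Y$ is $\m^k_{t'}(Z_0)$. Hence $\m_{t'}(Z_0)=0$, and then $\m_R(Y_0)=0$ by Lemma \ref{variation}(i). It follows that $|\pi|=|\m_R^k|$, so the first marginal of $\pi$ is all of $\m_R^k$.

Now let $(Y,Z)$ be any cut between $S_R$ and $S_t$. Lemma \ref{three}, applied to $\pi|_{Y\times S_{t'}}$, gives $\m_t^k(Z)\ge\m_R^k(Y)$.
\end{proof}

\subsection{Proof of the inradius estimate}
We have $\int_s^R|\m_t|\,dt\sim R^N$ as $R\to\infty$. Together with \eqref{shell}, this allows us to fix $t\in(0,s)$ and $R\ge1/\delta$ such that
\begin{equation}\label{choice}
P:=|\m_t|\le N(1+3\delta),\qquad|\m_R|\ge N(1-\delta)R^n.
\end{equation}
Such pairs form a set of positive measure. We may thus also require that Lemma \ref{hall} holds for $(t,R)$ and that, for a.e.\ $\tau\in(0,1/k_+)$, Lemma \ref{hall} holds for $(t,-\tau)$ and Lemma \ref{three} holds for $(-\tau,t,R)$. Fix such a $\tau$.

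For $l\in\{R,-\tau\}$ and $k\in[k_-,k_+]$, let $(Y_{l,k},Z_{l,k})$ be the cut given by Lemma \ref{maxflow} for the measures $\m_l^k$ and $\m_t^k$. Put
$$z_l(k)=\m_t(Z_{l,k}),\qquad\beta_l(k)=\left(\frac{1+kl}{1+kt}\right)^n,\qquad\Phi_l(\beta)=\max_{\text{cuts }(Y,Z)}\big(\m_l(Y)-\beta\m_t(Z)\big).$$
The function $\beta_R$ is strictly increasing, and $\beta_{-\tau}$ is strictly decreasing. The function $\Phi_l$ is convex and Lipschitz, and $-z_l(k)$ is a subgradient of $\Phi_l$ at $\beta_l(k)$. In particular, $z_R$ is non-increasing and $z_{-\tau}$ is non-decreasing. We have $\Phi_l(\beta)\ge|\m_l|-\beta P$, while Lemma \ref{hall} gives $\Phi_R(\beta_R(k_+))=\Phi_{-\tau}(\beta_{-\tau}(k_-))=0$. Integrating the derivative of $\Phi_l\circ\beta_l$, we get
\begin{equation}\label{two}
|\m_R|\le P\beta_R(k_-)+\int_{k_-}^{k_+}z_R\,\beta_R'\,dk,\qquad|\m_{-\tau}|\le P\beta_{-\tau}(k_+)-\int_{k_-}^{k_+}z_{-\tau}\,\beta_{-\tau}'\,dk.
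\end{equation}

We claim that $Z=Z_{-\tau,k_1}\cap Z_{R,k_2}$ is $\m_t$-null whenever $k_1<k_2$. Pick a rational $k\in(k_1,k_2)$. Restrict the two flows provided by Lemma \ref{maxflow} to $Y_{-\tau,k_1}\times Z$ and $Y_{R,k_2}\times Z$, and multiply them by constants so that both have second marginal $\m_t^k|_Z$. Their first marginals are then at most $\gamma\m^k_{-\tau}$ and $\gamma\m^k_R$, where
$$\gamma=\max\left\{\frac{\beta_{-\tau}(k)}{\beta_{-\tau}(k_1)},\frac{\beta_R(k)}{\beta_R(k_2)}\right\}<1.$$
Glue them along the common marginal and divide by $\gamma$. Since $\prec$ is transitive, the result is a flow between $\m^k_{-\tau}$ and $\m_R^k$. It has mass $\m_t^k(Z)/\gamma$ and is concentrated on $Y_{-\tau,k_1}\times Y_{R,k_2}$. Lemma \ref{three} gives $\m_t^k(Z)\ge\m_t^k(Z)/\gamma$, which proves the claim.

Consequently $z_{-\tau}\le P-z_R$ at every interior continuity point of $z_R$. Let $\nu$ be the measure on $[k_-,k_+]$ with mass $P$ and $\nu((k,k_+])=z_R(k)$ for a.e.\ $k$. It does not depend on $\tau$, and it plays the role of the distribution of the mean curvature. For $\varphi\in C^1$ we have $\int\varphi\,d\nu=P\varphi(k_-)+\int z_R\,\varphi'\,dk$. Thus \eqref{two} gives $|\m_l|\le\int\beta_l\,d\nu$ for both values of $l$, and therefore
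\begin{equation}\label{HK}
|\m_R|\le\int(1+kR)^nd\nu(k),\qquad|\m_{-\tau}|\le\int(1-k\tau)^nd\nu(k)\quad\text{for a.e. }\tau\in(0,1/k_+).
\end{equation}

Let $x_0$ be a minimum point of $f$ and let $\tau_*=-f(x_0)$. Then $B(x_0,\tau_*)\subset F$. If $\tau_*\ge1/k_+$, we are done. Otherwise, \eqref{choice} and \eqref{HK} give
$$N-C\delta\le\int k^nd\nu,\qquad N=N\int_0^{\tau_*}|\m_{-\tau}|\,d\tau\le\int\frac{1-(1-k\tau_*)^N}k\,d\nu.$$
Add the first inequality to $n$ times the second. The function $k^n+n/k$ has a critical point at $k=1$, so it is at most $N+C\delta$ on $[k_-,k_+]$. Hence
$$N^2-C\delta\le N(1+3\delta)\Big(N+C\delta-\frac n{k_+}(1-k_+\tau_*)^N\Big).$$
It follows that $(1-k_+\tau_*)^N\le C\delta$, and so $\tau_*\ge1-C\sqrt\delta-C\delta^{1/N}$. This proves Proposition \ref{inradius}, and with it \eqref{iso-stab}.\hfill$\square$

\subsection{Sharpness of the exponent in \eqref{iso-stab}}
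Let $N\ge2$. The convex set
$$X_\eta=\{x\in\mathbb R^2:x_2\ge\max\{|x_1|,\eta\}\},$$
with the Euclidean distance and the measure $x_2^{N-2}dx$, is a $\CD(0,N)$ space. Its asymptotic volume ratio does not depend on $\eta\geq 0$. The set $E_\eta=X_\eta\cap\{|x|<1\}$ has deficit $0$ for $\eta=0$, and hence deficit $O(\eta^N)$ for small $\eta$.

Suppose that $\m(E_\eta\triangle B(z,r))=o(\eta)$ along a sequence $\eta\to0$, with $z\in X_\eta$. Then $(z,r)\to(0,1)$. In polar coordinates the boundary of the disc is $r+z_1\cos\vartheta+z_2\sin\vartheta+O(|z|^2)$. The functions $1,\cos\vartheta,\sin\vartheta$ are linearly independent on $[\frac\pi4,\frac{3\pi}4]$, so the symmetric difference has measure at least $c|z|\ge c\eta$ for some $c>0$. This contradiction completes the proof of Theorem \ref{iso}.\hfill$\square$

\section{Stability of the log-Sobolev inequality: proof of Theorem \ref{main}}\label{sec4}

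In this section constants depend only on $p$ and $N$. Since $\mathcal A(u)\le2$, inequality \eqref{improved} follows from \eqref{close}. We prove \eqref{close} and \eqref{cone} with $\delta(u)$ replaced by an arbitrary small number $\delta>\delta(u)$, and we put $\eps=\delta^{1/\kappa}\ge\sqrt\delta$. These conclusions pass to limits in $\delta$ and to $W^{1,p}$-limits in $u$. Indeed, by Bishop--Gromov, $G_{x_0,\ell}$ gives a definite mass to $B(x_0,\ell)$, so the centres remain in a bounded set.

We may therefore assume that
$$0\le u\in{\rm Lip}_c(X),\qquad\m(\{u=t\})=0\ \text{ for all }t>0,\qquad\ell_u=1.$$
To see this, replace $u$ by $|u|$ and multiply it by cut-off functions; the entropy converges by dominated convergence. Then approximate by nonnegative Lipschitz functions supported in a fixed ball; along such a sequence the entropy is lower semicontinuous by Fatou's lemma. Next, multiply by $e^{-\eta d(o,\cdot)}$, with $o\in X$ fixed and $\eta$ small. Positive level sets belonging to different values of $\eta$ meet inside a sphere, which is a null set. So, for all but countably many $\eta$, all positive level sets are null. Finally, renormalize and rescale.

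\subsection{Decomposition of the deficit}
We keep track of the losses in the transport proof of the log-Sobolev inequality \cite{Cordero,BDK}, applied to the decreasing rearrangement of $u$. On $[0,\infty)$, let $d\omega=Nr^ndr$ and
$$g(r)=e^{-r^q}/\Gamma(\tfrac Nq+1),\qquad\text{so that}\quad\int g\,d\omega=1,\quad\int r^qg\,d\omega=\frac Nq.$$
Let $\rho=u^p$ and $\mu=\rho\m$, and let $w=|D\rho|/(q\rho)$ on $\{\rho>0\}$. The normalization $\ell_u=1$ gives
$$\int w^pd\mu=\frac Nq,\qquad\delta(u)=\int g\log g\,d\omega-\int_X\rho\log\rho\,d\m.$$
The function $r(t)=\m(\{\rho>t\})^{1/N}$ is continuous and strictly decreasing on $[0,\max\rho]$. Let $\hat\rho$ be its inverse, extended by $0$. Define $T:(0,r(0))\to(0,\infty)$ by $\int_0^{T(r)}g\,d\omega=\int_0^r\hat\rho\,d\omega$. Then $T$ is $C^1$, and
$$J:=T'\,(T/r)^n=\hat\rho/g(T).$$
By composing with $x\mapsto r(\rho(x))$, we also regard $r,T,T',J$ as functions defined $\mu$-a.e.\ on $X$. Under $\mu$, the law of $r$ is $\hat\rho\,\omega$ and the law of $T$ is $g\,\omega$. In particular, $\int\log J\,d\mu=-\delta(u)$.

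With $\psi(y)=y-1-\log y$, consider the nonnegative quantities
$$\Theta=\psi(T')+n\psi(T/r),\qquad\mathcal Y=\frac{T^q}q+\frac{w^p}p-Tw,\qquad\Delta(t)=\Per(\{\rho>t\})-Nr(t)^n.$$
We have $N+\log J+\Theta=T'+nT/r$. Integrating and using the layer cake formula, we get
$$N-\delta(u)+\int\Theta\,d\mu=\int_0^{r(0)}\hat\rho\,(Nr^nT)'\,dr=\int_0^{\max\rho}Nr(t)^n\,T(r(t))\,dt.$$
On the other hand, \eqref{coarea} gives
$$\int_0^{\max\rho}\Per(\{\rho>t\})\,T(r(t))\,dt\le q\int Tw\,d\mu=N-q\int\mathcal Y\,d\mu.$$
Therefore
\begin{equation}\label{decomp}
\int\Theta\,d\mu+q\int\mathcal Y\,d\mu+\int_0^{\max\rho}T(r(t))\Delta(t)\,dt\le\delta.
\end{equation}

\begin{lemma}\label{oned}
One has
\begin{equation}\label{rearr}
\int|\hat\rho-g|\,d\omega\le C\sqrt\delta.
\end{equation}
Moreover, there is a function $\mathcal E\ge0$ with $\int_X\mathcal E\,d\m\le C\sqrt\delta$ such that, at a.e.\ point of $X$,
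\begin{equation}\label{slope}
|D\rho|\le q\rho\,a^{q-1}+\max\{1,1/a\}\,\mathcal E\qquad\text{for all }a>0\text{ with }g(a)\le\rho.
\end{equation}
\end{lemma}

\begin{proof}
We have $2\psi(y)\ge\log^2y$ for $y\ge1$, and $2\psi(y)\ge(1-y)^2$ for $y\le1$. Hence $(\log J)_+\le C\sqrt\Theta$ and $(1-T/r)_+\le C\sqrt\Theta$. Since $g(r)/\hat\rho(r)=J^{-1}e^{T^q-r^q}$,
$$(1-g/\hat\rho)_+\le(\log J)_++\min\{1,(r^q-T^q)_+\}\le C(1+T^q)\sqrt\Theta;$$
for the last step, distinguish the cases $T\ge r/2$ and $T<r/2$. We integrate with respect to $\mu$ and use the Cauchy--Schwarz inequality and \eqref{decomp}. As $\hat\rho$ and $g$ have the same mass, \eqref{rearr} follows.

On the set $\{w>T^{q-1}\}$, Taylor's formula gives $\mathcal Y\ge c\,w^{p-2}(w-T^{q-1})^2$. On the same set, $w^{2-p}\le1+w^p+T^{q-2}$. The last function has $\mu$-integral at most $C$, because $N+q>2$. By Cauchy--Schwarz, $\int(w-T^{q-1})_+d\mu\le C\sqrt\delta$. So we may take
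$$\mathcal E=q\rho\,\big((\log J)_++(w-T^{q-1})_+\big)\ \text{ on }\{\rho>0\},\qquad\mathcal E=0\ \text{ elsewhere}.$$
Indeed, if $g(a)\le\rho$, then $T^q\le a^q+\log J$. The concavity of $y\mapsto y^{1/p}$ gives $T^{q-1}\le a^{q-1}+(\log J)_+/a$, and \eqref{slope} follows.
\end{proof}

\subsection{Choice of the centre and proof of \eqref{cone}}
Define $\Xi$ on $[0,g(0)]$ by $\Xi(g(a))=-g'(a)=qa^{q-1}g(a)$ and $\Xi(0)=0$. Then $\Xi'(g(a))=qa^{q-1}-(q-1)/a$. Fix $r_*=r_*(p,N)\ge1$ such that
\begin{equation}\label{Xi}
\Xi'\ge N\quad\text{on }(0,g(r_*)].
\end{equation}
By \eqref{rearr} and the layer cake formula, $|r(t)-g^{-1}(t)|\le C\sqrt\delta$ on a subset of $[g(r_*+1),g(r_*)]$ of at least half its length. For these levels \eqref{rearr} also gives $T(r(t))\ge1/2$, provided that $\delta$ is small. By \eqref{decomp}, one of them has $\Delta(t)\le C\delta$. Write this level as $g(r_0)$, with $r_0\in[r_*,r_*+1]$, and let $E=\{\rho>g(r_0)\}$. Then
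$$|r_E-r_0|\le C\sqrt\delta,\qquad\delta_{\rm iso}(E)\le C\delta.$$
Theorem \ref{iso} provides $x_0$ with $\m(E\triangle B(x_0,r_E))\le C\eps$. Now \eqref{onescale} gives \eqref{cone}. With $B=B(x_0,r_0)$, it follows that
\begin{equation}\label{EB}
\m(E\triangle B)\le C\eps.
\end{equation}
Moreover, $|\m(B(x_0,r))-r^N|\le C\eps(1+r^N)$ for all $r>0$. Integrating by parts, we get
\begin{equation}\label{radint}
\Big|\int_X\zeta(d_0)\,d\m-\int\zeta\,d\omega\Big|\le C\eps\int_0^\infty(1+r^N)\,|d\zeta|(r)
\end{equation}
for every function $\zeta$ of bounded variation that vanishes at infinity.

\subsection{Proof of the stability estimate \eqref{close}}
We bound $\rho-g(d_0)$ from below outside $B$ and from above inside $B$.

\smallskip\noindent\textit{Outside $B$.} Let $v=\big(g(\max\{d_0,r_0\})-\rho\big)_+$. We apply Lemma \ref{radial} to $V=v/\max\{d_0,1\}$. On $\{v=0\}$ we have $\partial^+V\le0$. At a.e.\ point of $\{v>0\}$ we have $|D\rho|\le\Xi(\rho)+\mathcal E$. This follows from \eqref{slope} with $a=g^{-1}(\rho)\ge1$ when $\rho>0$, and from $|D\rho|=0$ when $\rho=0$. Hence, a.e.\ on $\{v>0\}\setminus B$, \eqref{Xi} gives
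$$NV+d_0\,\partial^+V=\frac{nv}{d_0}+\partial^+v\le nv-\Xi(g(d_0))+\Xi(\rho)+\mathcal E\le-v+\mathcal E.$$
On $\{v>0\}\cap B\subset B\setminus E$, the left side is at most $C+C\mathcal E$. By Lemma \ref{radial} and \eqref{EB},
\begin{equation}\label{outside}
\int_{X\setminus B}(g(d_0)-\rho)_+\,d\m\le C\eps.
\end{equation}

\smallskip\noindent\textit{Inside $B$.} Let $\bar\rho=\min\{\rho,g(0)\}$, and note that \eqref{slope} also holds for $\bar\rho$. Let $\zeta$ be a standard smooth cut-off function, equal to $1$ on $[0,r_0]$ and to $0$ on $[r_0+1,\infty)$. Put
$$v=\big(\bar\rho-g(\min\{d_0,r_0\})\big)_+,\qquad K=qr_0^{q-1},\qquad V=-\zeta(d_0)e^{Kd_0}v.$$
With $M=g(0)e^{K(r_0+1)}$, the function $M\zeta(d_0)+V$ is nonnegative. We apply Lemma \ref{radial} to it. Since $\int(N\zeta+r\zeta')\,d\omega=0$, estimate \eqref{radint} gives
$$\int_X(NV+d_0\,\partial^+V)\,d\m\ge-C\eps.$$
The integrand vanishes a.e.\ on $\{v=0\}$. At a.e.\ point of $\{v>0\}\cap B$, \eqref{slope} with $a=d_0$ gives
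$$\partial^+(-v)\le|D\bar\rho|+g'(d_0)\le Kv+\max\{1,1/d_0\}\,\mathcal E,$$
so there the integrand is at most $-v+C\mathcal E$. On $\{v>0\}\setminus B\subset E\setminus B$ it is at most $C+C\mathcal E$, by \eqref{slope} with $a=r_0$. Thus $\int_Bv\,d\m\le C\eps$. By \eqref{rearr} we have $\int_X(\rho-\bar\rho)\,d\m\le C\sqrt\delta$, and therefore
\begin{equation}\label{inside}
\int_B(\rho-g(d_0))_+\,d\m\le C\eps.
\end{equation}

\smallskip\noindent\textit{Conclusion.} By \eqref{EB}, the bound on $\rho-\bar\rho$, \eqref{rearr} and \eqref{radint},
$$\int_B\rho\,d\m=\int_E\rho\,d\m+O(\eps)=\int_0^{r_0}g\,d\omega+O(\eps)=\int_Bg(d_0)\,d\m+O(\eps).$$
Also $\int_Xg(d_0)\,d\m=1+O(\eps)$. Thus $\rho-g(d_0)$ has integral $O(\eps)$ on each of the sets $B$ and $X\setminus B$. Together with \eqref{outside} and \eqref{inside}, this yields $\int_X|\rho-g(d_0)|\,d\m\le C\eps$. Normalizing $g(d_0)$ gives \eqref{close}.\hfill$\square$

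\subsection{Sharpness of the exponent in \eqref{improved}}
We give three families $u_\eta$, $\eta\to0$, and show for each of them that $\mathcal A(u_\eta)\ge c\eta$. The functions $1,r^q,r^{q-1}$ are linearly independent. Hence, for $(b,\lambda,z)$ near $(g(0),1,0)$,
\begin{equation}\label{indep}
\int_1^2\big|be^{-\lambda|r-z|^q}-g(r)\big|\,dr\ge c\big(|b-g(0)|+|\lambda-1|+|z|\big).
\end{equation}
In each example we argue by contradiction, assuming that Gaussians $be^{-\lambda d(x,\cdot)^q}$ are at $L^1$-distance $o(\eta)$ from $u_\eta^p$ along a sequence. Their superlevel sets are balls centred at $x$. Along a subsequence and for a.e.\ level, these balls differ from the superlevel sets of $g(r)$ by sets of vanishing measure. Levels close to $g(0)$, together with $\m(B(x,R))\ge R^N$, show that the radial coordinate of $x$ tends to $0$. Two distinct levels then show that $(b,\lambda)\to(g(0),1)$.

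\smallskip
(a) On $([0,\infty),|\cdot|,\omega)$, let $u_\eta^p=g\,(1+\eta\zeta)$, where $0\ne\zeta\in C_c^\infty(3,4)$ and $\int\zeta g\,d\omega=0$. The deficit is smooth in $\eta$, nonnegative, and zero at $\eta=0$. So $\delta(u_\eta)=O(\eta^2)$. By \eqref{indep}, the parameters of the Gaussians are within $o(\eta)$ of $(g(0),1,0)$. Their distance from $u_\eta^p$ on $[3,4]$ is then at least $c\eta$, a contradiction. Thus the exponent in \eqref{improved} cannot be smaller than $2$.

\smallskip
(b) On the $\CD(0,N)$ space $([\eta,\infty),|\cdot|,\omega)$, let $u_\eta^p$ be the normalized restriction of $g$. The normalizing constant, the energy and the entropy differ by $O(\eta^N)$ from their values at $\eta=0$. So $\delta(u_\eta)=O(\eta^N)$. Every centre satisfies $z\ge\eta$, which contradicts \eqref{indep}. Thus the exponent cannot be smaller than $N$.

\smallskip
(c) Let $N\ge2$ be an integer. Let $h$ be a smooth concave function on $[\eta,\infty)$ with $h(r)=r-\eta$ near $\eta$ and $h(r)=r/2$ for $r\ge3\eta$. Then $dr^2+h(r)^2g_{\mathbb S^{N-1}}$ is a smooth complete metric on $\mathbb R^N$ with nonnegative sectional curvature and with its pole at $r=\eta$. Let $u_\eta^p$ be proportional to $g(r)$. As in (b), $\delta(u_\eta)=O(\eta^N)$.

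Let $D$ be the distance from the centre $x$ to the pole, and let $\vartheta$ be the angle at the pole between $x$ and a point $y$ with $1\le r\le2$. Since $(r-\eta)/2\le h(r)\le r-\eta$ everywhere,
$$r-\eta-D\cos(\vartheta/2)\le d(x,y)\le r-\eta-D+D\vartheta.$$
On each sphere with $1\le r\le2$, the values of $d(x,\cdot)$ on $\{\vartheta\ge2\pi/3\}$ therefore exceed those on $\{\vartheta\le1/4\}$ by at least $D/4$. As $u_\eta$ is radial, this forces $D=o(\eta)$. Then $d(x,\cdot)=r-\eta+o(\eta)$, which contradicts \eqref{indep} with $z=\eta$. This completes the proof of Theorem \ref{main}.\hfill$\square$

\subsection{Equality cases: proof of Corollary \ref{rigid}}
If $\delta(u)=0$, then \eqref{close} and \eqref{cone} show that $X$ is a volume cone at $x_0$ and that $|u|^p=G_{x_0,\ell_u}$. The function $u/|u|$ is locally Sobolev and takes only the values $\pm1$, so it is constant by the Poincar\'e inequality. If $\delta_{\rm iso}(E)=0$, then $E=B(x_0,r_E)$ up to a null set, and $X$ is a volume cone at $x_0$ by \eqref{onescale}.

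Conversely, on a volume cone we have $(d_0)_\#\m=\omega$. Since $|\nabla d_0|\le1$ and $\Per\le\m^+$, the Gaussians and the balls centred at $x_0$ have nonpositive deficit, and hence zero deficit.\hfill$\square$

\section{Final remarks}\label{sec5}

\begin{itemize}
\item[I.] \textit{Stronger distances.} Since $|a-b|^p\le|a^p-b^p|$ for $a,b\ge0$, estimate \eqref{close} also bounds the $L^p$-distance from $|u|$ to $G_{x_0,\ell_u}^{1/p}$ by $C\delta(u)^{1/(p\kappa)}$. We have not determined the optimal exponent for this distance, nor the optimal exponent in Theorem \ref{iso} for $1<N<2$.

\item[II.] \textit{The Gaussian log-Sobolev inequality.} It is asked in \cite[\S6]{BKT} whether the Gaussian inequality of \cite[Theorem 1.3]{BKT} extends from $\RCD(0,N)$ to $\CD(0,N)$ spaces. In its stated form it does not. On the volume cone $(\mathbb R^2,\|\cdot\|_\infty,\mathcal L^2)$ its additive term vanishes. By linearization it would then give ${\rm Var}(v)\le\int|\nabla v|^2$ for the probability measure proportional to $e^{-\|x\|_\infty^2/2}dx$. However, $v(x)=x_1$ has $|\nabla v|=1$ and variance $4/3$.
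\end{itemize}

\end{document}
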